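\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[hidelinks]{hyperref}
\newcommand{\proofstep}[1]{\par\medskip\noindent\textit{#1.}\ }
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\ri}{\mathrm i}
\newcommand{\bmu}{\bm u}
\newcommand{\bmy}{\bm y}
\newcommand{\bme}{\bm e}
\newcommand{\bmh}{\bm h}
\newcommand{\bmw}{\bm w}
\newcommand{\boxi}{\bm\xi}
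\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cum}{cum}
\DeclareMathOperator{\spec}{spec}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf\Large Bulk universality of random regular graphs:\\ an elementary proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Let $A$ be the adjacency matrix of a uniform simple $d$-regular graph on $N$
vertices, with $d\ge3$ fixed. OpenAI and He, Huang and Wang recently showed
that, at each fixed bulk energy, the rescaled eigenvalues of $A$ converge to the
$\mathrm{Sine}_1$ process. We give a short proof which uses no entropy, no
previously known local law, and neither loop equations nor Dyson Brownian motion.
We cut some edges and impose an absorbing condition at the loose ends. The Green
function on these ends is a bounded exchangeable matrix. One cavity identity for
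this matrix yields both a local law down to the scale $1/N$ and Gaussian limits
for the eigenvectors. Switching invariance then forces the resolvent on $n$
random vertices to have the circular orthogonal ensemble as its limiting Cayley
transform, and its extreme eigenvalues determine the point process.
\end{abstract}

\tableofcontents\bigskip

\section{Introduction}
Fix an integer $d\ge3$, and draw $\cG$ uniformly from the simple $d$-regular
graphs with vertex set $\{1,\dots,N\}$. The size $N$ tends to infinity through all
values with $dN$ even. Let $A$ be the adjacency matrix, with eigenvalues
$\lambda_1\ge\dots\ge\lambda_N$, real orthonormal eigenvectors
$\bmu_1,\dots,\bmu_N$, and resolvent $G(z)=(A-z)^{-1}$. The \emph{bulk} is the
interval $(-2\sqrt{d-1},2\sqrt{d-1})$. On it the limiting eigenvalue
density~\cite{Kesten,McKay} is
\[
 \rho_d(x)=\frac{d\sqrt{4(d-1)-x^2}}{2\pi(d^2-x^2)}.
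\]

Bulk universality says that, on the scale of the mean spacing, the eigenvalues
look like those of the Gaussian Orthogonal Ensemble (GOE). At a fixed energy this
is known for Wigner matrices~\cite{BEYY} and for Erd\H os--R\'enyi graphs down to
polylogarithmic degree~\cite{HK}. For regular graphs it was predicted
in~\cite{JMRR}. Switchings gave a local law~\cite{BKY} and then
universality~\cite{BHKY} for polynomially growing degree. Bourgade and
Huang~\cite{BH} reached polylogarithmic degree by showing that loop equations
characterize the limit. At fixed degree, the local law was proved
in~\cite{BHY,HY} and edge universality in~\cite{HMY}.

The fixed-degree bulk problem was solved in 2026 by OpenAI~\cite{OAI} and by He,
Huang and Wang~\cite{HHW}. We give a simpler proof of their theorem. As
in~\cite{HHW}, let $\Theta_1$ be the $\mathrm{Sine}_1$ process, the
translation-invariant bulk limit of the GOE, scaled to have intensity $1/\pi$.

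\begin{mainthm}[Convergence at a fixed energy]
For every $d\ge3$ and every deterministic $E$ in the bulk,
\[
 \sum_{j=1}^N\delta_{N\pi\rho_d(E)(\lambda_j-E)}\ \Longrightarrow\ \Theta_1
 \qquad(N\to\infty),
\]
where locally finite counting measures on $\R$ carry the vague topology.
\end{mainthm}

Both earlier proofs begin with the local law of Huang and Yau~\cite{HY}. Both then
develop a version of the entropy method of Backhausz and Szegedy~\cite{BS} with
polynomial error bounds. To identify the limit, \cite{HHW} uses the
characterization theorem of~\cite{BH}, and \cite{OAI} uses fixed-energy
universality of Dyson Brownian motion~\cite{LSY}. We use none of these results.
The paper~\cite{HHW} also treats gaps at a fixed label and correlation measures,
in its appendices; we do not reprove those supplements.

Our argument passes through two intermediate theorems. For $\Im z>0$ define
$g=g(z)$ and $m=m(z)$ by
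\begin{equation}\label{eq:gm}
 (d-1)g^2+zg+1=0,\quad \Im g>0,\qquad m=-\frac1{z+dg}=\frac g{1-g^2},
\end{equation}
and extend them continuously to the bulk. Sample $n$ independent uniform oriented
edges $(v_i,v_i')$ of $\cG$, and set
\begin{equation}\label{eq:W}
\begin{gathered}
 W=(\bme_{v_1},\bme_{v_1'},\dots,\bme_{v_n},\bme_{v_n'}),\qquad
 J=I_n\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix},\\
 K_0(z)=(g^{-1}+J)^{-1}=m(I-gJ).
\end{gathered}
\end{equation}
Each diagonal block of $K_0$ is the Green function of the $d$-regular tree on an
edge.

\begin{theorem}[Microscopic local law]\label{th:local}
Let $\mathcal I$ be a compact interval in the bulk.

\noindent\textup{(i)} There is $C=C(d,\mathcal I)$ such that
$\PP(|G_{oo}(z)|>s)\le Cs^{-2}$ for every vertex $o$ and all $s>0$,
$\Re z\in\mathcal I$ and $1/N\le\Im z\le1$.

\noindent\textup{(ii)} Fix $n$ and a bulk energy $E$. If $z_N\to E$ and
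$N\Im z_N\to\infty$, then $W^TG(z_N)W\to K_0(E)$ in probability.
\end{theorem}

\begin{theorem}[Gaussian waves on an edge]\label{th:gauss}
Fix a bulk energy $E$ and $L>0$. Let $\mathcal E_N$ be the span of the $\bmu_j$
with $N|\lambda_j-E|\le L$, and let $\E_*$ average over a uniform oriented edge
$(v,v')$, with the graph fixed. Then
\[
 \sup_{\substack{\bmu,\bmu'\in\mathcal E_N\\|\bmu|,|\bmu'|\le L}}
 \left|\E_*e^{\ri\sqrt N(\bmu(v)+\bmu'(v'))}
 -\exp\Bigl(-\frac{|\bmu|^2+|\bmu'|^2}2-\frac Ed\,\bmu\cdot\bmu'\Bigr)\right|
 \xrightarrow{\ \PP\ }0.
\]
\end{theorem}

Theorem~\ref{th:local} concerns typical vertices and has much weaker probability
bounds than~\cite{HY}, but it loses no logarithm in the spectral scale. This is why
we need no rate in Theorem~\ref{th:gauss}. Gaussian limits with a possible loss of
variance are due to~\cite{BS}, and variance one in the bulk is due
to~\cite{HHW,OAI}; only our proof of Theorem~\ref{th:gauss} is new.

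\subsection{Proof ideas}

Near the real axis the entries of $G$ have no useful deterministic bound. We
therefore leave $k$ half-edges unmatched, call them \emph{leads}, and give each the
boundary weight $g$. Since $\Im g>0$, the Green function on the leads is bounded
in operator norm, however small $\Im z$ is. Write it as $m+X$. The leads are
exchangeable, so a typical off-diagonal entry of $X$ is $O(k^{-1/2})$. Deleting the
vertex of a lead $a$ creates up to $d-1$ new leads $i$, and
\[
 X_{aa}\approx g^2\sum_iX'_{ii},\qquad X_{ab}\approx-g\sum_iX'_{ib}.
\]
Averages over all leads change by only $O(1/k)$ under this deletion. The first
relation thus gives a closed inequality for the mean square of the diagonal. We
solve it by continuity in $k$, starting from $k=dN$, where the diagonal vanishes.
Theorem~\ref{th:local} follows.

In the bulk $|g|=(d-1)^{-1/2}$, so the second relation is one step of a central
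limit theorem. It multiplies a cumulant of order $q$ by a number of modulus
$(d-1)^{1-q/2}$, which differs from one unless $q=2$. We deduce that fixed corners
of $X$ are rotation invariant, up to errors smaller than every power of $k$. One
such error is a sum of squares that dominates the $q$th cumulant of each
eigenvector, up to a fixed power of $k$. This gives Theorem~\ref{th:gauss}.

Finally, let $S$ be a limit of the normalized matrix $W^TGW$ at a \emph{real}
energy, and let $U=(S-\ri)(S+\ri)^{-1}$. Gaussianity makes the law of $U$ invariant
under $U\mapsto TUT^T$ for orthogonal $T$. A switching acts in the same way with a
unitary $T$, and together they generate a group containing $SU(2n)$. This leads to
the circular orthogonal ensemble (COE). For large $n$, the extreme eigenvalues of a
random $n\times n$ sample of the resolvent, divided by $n$, are close to the
reciprocals of the rescaled eigenvalues of $A$. Hence $A$ and the COE have the same
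local limit.

\paragraph{Earlier ideas used here.}
The combination of Gaussian eigenvector values on sampled edges with an exact
switching, to produce a continuous symmetry, comes from~\cite{HHW,OAI}; the latter
also sends the number of edges to infinity after $N$. The weight $g$ is the tree
extension of~\cite{BHY,HY}, where resampling supplies exchangeability. Absorbing
leads are standard in scattering theory~\cite{MW}, and cavity arguments with
unmatched half-edges are used for spin systems~\cite{CP}. The link between the COE
and Cauchy-distributed resolvent compressions appears in~\cite{Brouwer};
see~\cite{AW} for the scalar case. The sine process is read from corners of Cauchy
matrices in~\cite{BO,AN}, and the spectrum of a kernel from a random sample
in~\cite{KG}. We isolate cumulants by Good's formula~\cite{Good}, and our use of a
positive definite kernel follows the idea of kernel two-sample tests~\cite{Gretton}.

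\paragraph{Logical dependencies of the proof.}
Apart from textbook facts, we quote two classical results.
\begin{itemize}
\item[(E1)] \cite{Bollobas} Put $d$ half-edges at each vertex and match all of them
uniformly. The resulting multigraph is simple with probability tending to
$e^{-(d^2-1)/4}$, and on this event it is distributed as $\cG$.
\item[(E2)] \cite{Dyson,Mehta} Let $\mathrm{COE}(n)$ be the law of $TT^T$, with $T$
Haar distributed on $U(n)$. If $\theta_1,\dots,\theta_n\in(-\pi,\pi]$ are its
eigenangles, then $\sum_j\delta_{n\theta_j/2}\Rightarrow\Theta_1$ as $n\to\infty$.
\end{itemize}
Section~\ref{sec:pp} uses Section~\ref{sec:wave} only through
Theorems~\ref{th:local} and~\ref{th:gauss}.

\paragraph{Organization and notation.}
Section~\ref{sec:wave} proves the two intermediate theorems, and
Section~\ref{sec:pp} proves the main theorem. We write $|\cdot|$ for Euclidean
length and $\|\cdot\|$ for operator norm. A scalar added to a matrix stands for a
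multiple of the identity. For complex symmetric matrices, $\Re$, $\Im$ and the bar
act entrywise. Constants $c,C>0$ may depend on $d$, $\mathcal I$, fixed exponents
and fixed test functions. They never depend on $N$, $k$ or $z$.

\paragraph{Probability spaces and order of limits.}
Most of Section~\ref{sec:wave} takes place in the matching model of (E1). An upper
bound on the expectation of a nonnegative variable transfers to $\cG$ at the cost
of a constant factor. In iterated limits, $N\to\infty$ always comes first.

\paragraph{Resolvent conventions.}
We take $z$ in $\cD=\{z:\Re z\in\mathcal I,\ 0<\Im z\le1\}$ and write
$\eta=\Im z$. When an energy $E$ is fixed, it lies in the interior of $\mathcal I$.
From~\eqref{eq:gm} we have, on the closure of $\cD$,
\begin{equation}\label{eq:gfacts}
\begin{gathered}
 \Im g\ge c,\qquad (d-1)|g|^2\le1,\qquad c\le|m|\le C,\\
 1+gm=m/g,\qquad \Im m=\bigl(|m|^2+|m/g|^2\bigr)\Im g.
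\end{gathered}
\end{equation}
At a bulk energy, $(d-1)|g|^2=1$ and $\Im m=\sigma:=\pi\rho_d(E)$. Since
$-gm=(1+zm)/d$,
\begin{equation}\label{eq:ImK0}
 \Im K_0(E)=\sigma\mathsf C,\qquad \mathsf C:=I+(E/d)J>0.
\end{equation}

\section{Local law and Gaussian wave limit}\label{sec:wave}

\subsection{Open graphs}

An \emph{open graph} $\cH$ has $N$ vertices, $d$ labelled half-edges at each vertex,
and a partial matching of the half-edges. The $k$ unmatched half-edges are its
\emph{leads}. Let $A_\cH$ be its adjacency matrix, a loop counting twice. Let $V$ be
the $N\times k$ matrix whose column $a$ is the coordinate vector of the vertex that
carries the lead $a$. Define
\[
\begin{gathered}
 G^\circ=(A_\cH-z-gVV^T)^{-1},\qquad X=V^TG^\circ V-m,\\
 \Phi=\frac1k\sum_a|X_{aa}|^2,\qquad t=\frac1k\sum_aX_{aa}.
\end{gathered}
\]
\emph{Opening} an edge turns its two halves into leads. \emph{Deleting} a vertex
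removes its half-edges and turns their partners at other vertices into leads.
Primes refer to a modified open graph $\cH'$.

\begin{lemma}[Deterministic bounds]\label{lem:ward}
For $\bmy\in\bC^N$,
\begin{equation}\label{eq:ward}
 \Im(\bmy^*G^\circ\bmy)=\eta|G^\circ\bmy|^2+(\Im g)\,|V^TG^\circ\bmy|^2.
\end{equation}
Consequently
\begin{equation}\label{eq:row}
 \|X\|\le C,\qquad \sum_{b\ne a}|X_{ab}|^2\le|m/g|^2+C|X_{aa}|.
\end{equation}
If $k\ge4d$ and $\cH'$ is obtained by deleting one vertex or matching two leads,
then
\begin{equation}\label{eq:lip}
 |\Phi-\Phi'|+|t-t'|\le C/k.
\end{equation}
\end{lemma}

\begin{proof}
We have $G^\circ-G^{\circ*}=2\ri\,G^{\circ*}(\eta+(\Im g)VV^T)G^\circ$, which
is~\eqref{eq:ward}. Taking $\bmy$ in the range of $V$ gives
$\|V^TG^\circ V\|\le1/\Im g$. Taking for $\bmy$ the column $a$ of $V$ gives
\[
 \Im(m+X_{aa})\ge(\Im g)\Bigl(|m+X_{aa}|^2+\sum_{b\ne a}|X_{ab}|^2\Bigr),
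\]
and the row bound follows from~\eqref{eq:gfacts}. For~\eqref{eq:lip}, note that
$\cH$ and $\cH'$ share all but $O(1)$ leads. On the shared leads, $X-X'$ has bounded
norm, and it has bounded rank by the resolvent identity. Its trace norm is
therefore bounded, and so is $\sum_a|X_{aa}-X'_{aa}|$.
\end{proof}

For $dN-k$ even, let $\cH_{N,k}$ be uniform among open graphs with $N$ vertices and
$k$ leads. A \emph{sample} is a uniform ordered list of distinct leads. The next two
facts hold because each operation is a bijection once the stated data are recorded.
\begin{itemize}
\item[(S1)] Opening $n$ distinct uniform oriented edges of $\cH_{N,k}$ gives
$\cH_{N,k+2n}$, and the new leads form a sample. Conversely, matching a sample of
two leads of $\cH_{N,k+2}$ gives $\cH_{N,k}$.
\item[(S2)] Delete from $\cH_{N,k}$ a fixed vertex, or the vertices of a sample.
Condition on the \emph{pattern}: the deleted vertices, the sampled leads, and which
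deleted half-edges were leads or were matched to each other. Then $\cH'$ is uniform
given its numbers of vertices and leads, and its new leads form a sample.
\end{itemize}
Let $i\ne j$ belong to a sample of bounded size, and let $\E_j$ average over $j$ with
everything else fixed. By~\eqref{eq:row},
\begin{equation}\label{eq:sample}
 \E_j|X_{jj}|^2\le C\Phi,\qquad \E_j|X_{ij}|^2\le C/k.
\end{equation}

\subsection{The cavity identity}

Delete from $\cH$ a set $\Omega$ of vertices that spans no edge and no loop. Let $B$
be the set of new leads, and let $\Lambda$ be any set of leads of $\cH$ outside
$\Omega$. Let $\iota$ be the $B\times\Omega$ matrix with $\iota_{io}=1$ if $i$ was
matched to a half-edge at $o$, and $\iota_{io}=0$ otherwise. Put
\[
 Y=X'|_{B\cup\Lambda},\qquad P=(-g\iota)\oplus I_\Lambda,\qquad
 \Sigma=(\iota\iota^T-I_B)\oplus0_\Lambda,\qquad \kappa=g^2/m.
\]
The diagonal of $\Sigma$ is zero.

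\begin{lemma}[Deleting vertices]\label{lem:cavity}
If $I-\kappa\Sigma Y$ is invertible, the matrix of entries of $G^\circ$ indexed by
$\Omega$ and by the vertices of the leads in $\Lambda$ equals
\begin{equation}\label{eq:cavity}
 m+\phi(Y),\qquad \phi(Y):=P^TY(I-\kappa\Sigma Y)^{-1}P.
\end{equation}
\end{lemma}

\begin{proof}
Let $V_B$ and $V_\Lambda$ be the matrices $V$ of the indicated leads. For
$\bm\alpha\in\bC^\Omega$ and $\bm\beta\in\bC^\Lambda$, put
$\bm\psi=G^\circ(\bm\alpha+V_\Lambda\bm\beta)$ and
\[
 \bmh=\bm\psi|_\Omega,\qquad \bmy=V_B^T\bm\psi,\qquad \bmy'=V_\Lambda^T\bm\psi,
 \qquad \bmw=(-g\bmy-\iota\bmh,\ \bm\beta).
\]
A vertex $o\in\Omega$ carries $d-(\iota^T\iota)_{oo}$ leads. The linear equation for
$\bm\psi$, read on $\Omega$ and off $\Omega$, therefore gives
\[
 \bmh/m+\iota^T(\bmy+g\iota\bmh)=\bm\alpha,\qquad (\bmy,\bmy')=(m+Y)\bmw.
\]
As $1+gm=m/g$, the second equation gives $\bmy+g\iota\bmh=(g/m)(Y\bmw)_B$. The first
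then gives $\bmh=m\bm\alpha-g\iota^T(Y\bmw)_B$. Hence
$(\bmh,\bmy')=m(\bm\alpha,\bm\beta)+P^TY\bmw$. Finally, since $1-g^2=g/m$,
\[
 \bmw_B=-g(\bmy+g\iota\bmh)-(g/m)\iota\bmh
 =-g\iota\bm\alpha+\kappa(\iota\iota^T-I)(Y\bmw)_B .
\]
Thus $\bmw=P(\bm\alpha,\bm\beta)+\kappa\Sigma Y\bmw$, and we solve for $\bmw$.
\end{proof}

\begin{lemma}[Deleting one vertex]\label{lem:one}
Let $\Omega=\{o\}$ and $\Lambda=\emptyset$, where $o$ has no loop.

\noindent\textup{(i)} If $o$ carries a lead $a$, then
$|X_{aa}-g^2\Tr Y|\le C\sum_{i\ne j}\bigl(|Y_{ij}|+|Y_{ii}Y_{jj}|\bigr)$.

\noindent\textup{(ii)} There are $\delta,C_0>0$ such that $|G^\circ_{oo}|\le C_0$
whenever $o$ carries a lead, and also whenever at most one of the entries
$(Y_{ij})_{i\le j}$ has modulus greater than $\delta$.
\end{lemma}

\begin{proof}
(i) Call the sum $\Delta$. Since $X$ and $Y$ are bounded, we may assume that $\Delta$
is small. The zero diagonal of $\Sigma$ gives $\|Y\Sigma Y\|\le C\Delta$. The
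identity $(I-\kappa\Sigma Y)(I+\kappa\Sigma Y)=I-\kappa^2\Sigma Y\Sigma Y$ then shows
that $I-\kappa\Sigma Y$ has a bounded inverse. Therefore
\[
 Y(I-\kappa\Sigma Y)^{-1}=Y+\kappa Y\Sigma Y(I-\kappa\Sigma Y)^{-1}=Y+O(\Delta).
\]
By~\eqref{eq:cavity}, $X_{aa}$ is $g^2$ times the sum of the entries of this matrix.

(ii) The first case follows from~\eqref{eq:row}. In the second, it suffices to bound
$\det(I-\kappa\Sigma Y)$ away from zero. If there is no large entry, or the large
entry is diagonal, the determinant is $1+O(\delta)$. If the large entry is $Y_{ij}$
with $i\ne j$, the determinant is $(1-\kappa Y_{ij})^2+O(\delta)$. Then
$|Y_{ii}|\le\delta$, and~\eqref{eq:row} gives
$|\kappa Y_{ij}|^2\le|g|^2+C\delta\le\frac12+C\delta$.
\end{proof}

\subsection{The local law}

\begin{proposition}[Smallness of the diagonal]\label{prop:diag}
For every integer $p\ge1$, the open graph $\cH_{N,k}$ satisfies
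$\E\Phi^p\le C_pk^{-p}$, uniformly in $N$, $1\le k\le dN$ and $z\in\cD$.
\end{proposition}

\begin{proof}
Since $\Re g^2=|g|^2-2(\Im g)^2$, there is $c_0\in(0,\frac12]$ such that
$r\Re g^2\le1-2c_0$ for $0\le r\le d-1$. We prove the bound for
$\Psi=\Phi+3|t|^2/c_0$. This variable is bounded, so we may assume $k\ge4d$.

\proofstep{1. Contraction under deletion}
Choose a uniform lead $a$ and put
\[
 Z=|X_{aa}|^2+3\Re(X_{aa}\bar t\,)/c_0,\qquad\text{so that}\qquad
 \E[Z\mid\cH]=\Psi.
\]
Delete the vertex $o$ of $a$. Let $\E'$ be the expectation given the pattern and
$\cH'$. By (S2) it averages over a sample $B$ of size $r\le d-1$. Set
$\tau=k^{-1}+\mathbf 1\{o\text{ has a loop}\}$. A loop at $o$ has probability
$O(1/N)$ and $k\le dN$, so $\E\tau\le C/k$. Lemma~\ref{lem:one}(i)
and~\eqref{eq:sample} give
\[
 X_{aa}=g^2\Tr Y+\mathcal R,\qquad \E'|\mathcal R|^2\le C(\Phi'^2+\tau).
\]
Moreover $\E'\Tr Y=rt'$ and $\E'|\Tr Y|^2\le r\Phi'+r^2|t'|^2$. We have
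$r|g|^2\le1$, and $r|g|^4\le\frac12$ because $d\ge3$. Young's inequality
and~\eqref{eq:lip} now yield
\begin{align*}
 \E'|X_{aa}|^2&\le\tfrac34\Phi'+\tfrac32|t'|^2+C(\Phi'^2+\tau),\\
 \E'\Re(X_{aa}\bar t\,)&\le(1-c_0)|t'|^2+C(\Phi'^2+\tau).
\end{align*}
Hence $\E'Z\le(1-c_0/2)\Psi'+C(\Psi'^2+\tau)$. For a small constant
$\varepsilon>0$ we obtain
\begin{equation}\label{eq:contract}
 \E'Z\le(1-c_0/4)\Psi'+C\tau\ \text{ if }\Psi'\le\varepsilon,\qquad
 \E'|Z|\le C(\Psi'+\tau)\ \text{ always}.
\end{equation}

\proofstep{2. A closed inequality below the threshold}
For $x\ge0$ let $\varphi(x)=x(\varepsilon-x)_+$ and
$f(x)=x^{p-1}(\varepsilon-x)_+^p$, so that $xf(x)=\varphi(x)^p$. Put
$\Upsilon=(\varphi(\Psi')+k^{-1})^{p-1}$. Suppose $|x-\Psi'|\le C/k$. As $\varphi$ is
Lipschitz, $f(x)\le C\Upsilon$ and $|\varphi(x)^p-\varphi(\Psi')^p|\le C\Upsilon/k$.
The identity
\[
 \Psi'\bigl(f(x)-f(\Psi')\bigr)=\varphi(x)^p-\varphi(\Psi')^p-(x-\Psi')f(x)
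\]
then gives $(\Psi'+\tau)|f(x)-f(\Psi')|\le C\tau\Upsilon$, uniformly over such $x$.
By~\eqref{eq:lip} these bounds apply to $x=\Psi$. With~\eqref{eq:contract} they give
\begin{align*}
 \E\varphi(\Psi)^p=\E[Zf(\Psi)]
 &\le\E[f(\Psi')\,\E'Z]+C\,\E[\tau\Upsilon]\\
 &\le(1-c_0/4)\,\E\varphi(\Psi)^p+C\,\E[\tau\Upsilon].
\end{align*}
Thus $\E\varphi(\Psi)^p\le C\,\E[\tau\Upsilon]$. The pattern determines $\tau$, and
given the pattern $\cH'$ is uniform with at least $k/2$ leads. Induction on $p$,
simultaneously for all $N$ and $k$ and starting from $\Upsilon=1$, proves
\begin{equation}\label{eq:cut}
 \E\varphi(\Psi)^p\le C_pk^{-p}.
\end{equation}

\proofstep{3. Continuity in the number of leads}
Start from the graph without edges and match random pairs of leads one at a time.
By (S1) this couples the graphs $\cH_{N,j}$ for $j=dN,dN-2,\dots,k$. Write $\Psi_j$
for the corresponding values of $\Psi$. Without edges $G^\circ=mI$, so
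$\Psi_{dN}=0$. Let $\Gamma(x)=\int_0^x\varphi^p$. By~\eqref{eq:lip},
\[
 \Gamma(\Psi_j)-\Gamma(\Psi_{j+2})\le Cj^{-1}\bigl(\varphi(\Psi_j)+j^{-1}\bigr)^p .
\]
Summing and using~\eqref{eq:cut}, we get
$\E\Gamma(\Psi_k)\le C\sum_{j\ge k}j^{-p-1}\le Ck^{-p}$. On the bounded range of
$\Psi$ we have $x^p\le C(\varphi(x)^p+\Gamma(x))$: use the first term for
$x\le\varepsilon/2$ and the second otherwise. This completes the proof.
\end{proof}

We record two ways of closing leads. First, sample $n$ independent uniform oriented
edges of $\cH_{N,k}$, define $W$ and $J$ as in~\eqref{eq:W}, and put
$K^\circ=W^TG^\circ W$. For fixed $k$ the edges are distinct with probability
$1-o(1)$. Opening them subtracts $W(g+J)W^T$ from $(G^\circ)^{-1}$. Hence
\begin{equation}\label{eq:close}
 K^\circ=\bigl((m+Y)^{-1}+g+J\bigr)^{-1}\qquad\text{if $\|Y\|$ is small},
\end{equation}
where, by (S1), $Y$ is the restriction of $X$ to a sample of $2n$ leads in
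$\cH_{N,k+2n}$. At $Y=0$ the right side is $K_0(z)$. Proposition~\ref{prop:diag}
and~\eqref{eq:sample} give $\E\|Y\|^2\le C_n/k$. Therefore
\begin{equation}\label{eq:Kcirc}
 K^\circ\xrightarrow{\ \PP\ }K_0(E)\qquad
 \text{as $N\to\infty$, $z\to E$, and then $k\to\infty$}.
\end{equation}

Second, for even $k$, obtain $\cH_{N,k}$ by opening $k/2$ uniform edges of the
multigraph in (E1), whose adjacency matrix and resolvent we still call $A$ and $G$.
Let $J'$ be the permutation matrix that exchanges the two halves of each opened
edge. Then
\begin{equation}\label{eq:open}
 A-z=(G^\circ)^{-1}+V(g+J')V^T,\qquad G=G^\circ-GV(g+J')V^TG^\circ.
\end{equation}
Each half-edge is opened with probability $k/(dN)$. So, if $\bmy$ depends only on
the multigraph,
\begin{equation}\label{eq:average}
 \E\bigl[|V^T\bmy|^2\bigm|A\bigr]=\frac kN|\bmy|^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:local}]
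(i) Suppose that $o$ has no loop in $\cH_{N,k}$ and $|G^\circ_{oo}|>C_0$. By
Lemma~\ref{lem:one}(ii), $o$ has no lead, and two different entries
$(Y_{ij})_{i\le j}$ exceed $\delta$. Of two different entries, one always involves an
index that the other does not. We can therefore apply~\eqref{eq:sample} and
Markov's inequality twice. By (S2) and Proposition~\ref{prop:diag},
\begin{equation}\label{eq:opentail}
 \PP\bigl(o\text{ has no loop},\ |G^\circ_{oo}|>C_0\bigr)
 \le C\,\E(\Phi'+k^{-1})^2\le Ck^{-2},
\end{equation}
where $\Phi'$ belongs to $\cH_{N-1,k+d}$.

Now fix a simple graph and open $k/2$ edges. Since
$|G\bme_o|^2=\Im G_{oo}/\eta$ and $N\eta\ge1$, equation~\eqref{eq:average} shows that
$|V^TG\bme_o|^2\le2k|G_{oo}|$ with probability at least $\frac12$. If this holds and
$|G^\circ_{oo}|\le C_0$, then~\eqref{eq:open} and~\eqref{eq:ward} give
$|G_{oo}|\le C_0+C(k|G_{oo}|)^{1/2}$, so $|G_{oo}|\le C_1k$. By~\eqref{eq:opentail}
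and (E1), $\PP(|G_{oo}|>C_1k)\le Ck^{-2}$ for all even $2\le k\le N$. As
$|G_{oo}|\le N$, this proves (i).

(ii) Fix an even $k$ and open $k/2$ edges of $\cG$, independently of $W$. With
probability $1-o(1)$ no sampled edge is opened. By~\eqref{eq:open}
and~\eqref{eq:ward},
\[
 \|W^TGW-K^\circ\|\le C\,\|V^TGW\|\,\|K^\circ\|^{1/2}.
\]
Part (i) gives $\E\Im G_{oo}\le C$, so~\eqref{eq:average} gives
$\E\|V^TGW\|^2\le Cnk/(N\eta)\to0$. Now apply~\eqref{eq:Kcirc}.
\end{proof}

\subsection{Approximate rotation invariance}\label{sec:rot}

Fix a bulk energy $E$. Number the leads of $\cH_{N,k}$ in uniformly random order,
and let $X_{[n]}$ be the top left $n\times n$ corner of $X$. In this subsection and
the next, $\varlimsup$ is the upper limit as $N\to\infty$ and $z\to E$ in $\cD$, with
$k$ fixed and $dN-k$ even. With probability $1-o(1)$ in this limit, the leads sit at
distinct vertices that span no edge or loop. Since $X$ is bounded, we may ignore the
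complementary event.

\begin{lemma}[Moments of the entries]\label{lem:moments}
For every $n$ and every even $p\ge4$,
$\varlimsup\E\|X_{[n]}\|^p\le C_{n,p}k^{-p/2}$.
\end{lemma}

\begin{proof}
Put $\alpha_k=\varlimsup\E|X_{11}|^p$ and $\beta_k=\varlimsup\E|X_{12}|^p$. Delete the
vertex of lead $1$. This leaves $k'=k+d-2$ leads, among which $B$ and lead $2$ form
a sample. Below, $i\ne j$ range over $B$. We use the inequality
\[
 \Bigl(\sum_ix_i\Bigr)^p\le\sum_ix_i^p+C\sum_{i\ne j}x_i^{p-1}x_j\qquad(x_i\ge0).
\]
Take $x_i=|X'_{ii}|$ or $x_i=|X'_{i2}|$. In either case~\eqref{eq:sample}, Young's
inequality and Proposition~\ref{prop:diag} give, for every $\varepsilon>0$,
\[
 \E x_i^{p-1}x_j\le C\,\E\bigl[x_i^{p-1}(\Phi'+k^{-1})^{1/2}\bigr]
 \le\varepsilon\,\E x_i^p+C_\varepsilon k^{-p/2}.
\]

Lemma~\ref{lem:one}(i) and the boundedness of $X'$ give
\[
 |X_{11}|^p\le2|g|^{2p}\Bigl(\sum_i|X'_{ii}|\Bigr)^p
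 +C\sum_{i\ne j}\bigl(|X'_{ij}|^p+|X'_{ii}|^{p-1}|X'_{jj}|\bigr).
\]
Since $2(d-1)|g|^{2p}\le\frac14$, we obtain
$\alpha_k\le\frac34\alpha_{k'}+C\beta_{k'}+Ck^{-p/2}$.

Let $\delta$ be small. If $\|X'|_B\|\le\delta$, then~\eqref{eq:cavity} with
$\Lambda=\{2\}$ gives $|X_{12}|\le(1+C\delta)|g|\sum_i|X'_{i2}|$. The event
$\|X'|_B\|>\delta$ has probability at most $C_\delta(\alpha_{k'}+\beta_{k'})+o(1)$. It
is determined by $\cH$ and lead $1$, and the average of $|X_{12}|^p$ over lead $2$ is
at most $C/k$. Since $(d-1)|g|^p\le\frac12$, we obtain
\[
 \beta_k\le\tfrac34\beta_{k'}+\frac Ck(\alpha_{k'}+\beta_{k'})+Ck^{-p/2}.
\]
For a large constant $M$, the bounded sequence $\gamma_k=\alpha_k+M\beta_k$ therefore
satisfies $\gamma_k\le\frac78\gamma_{k+d-2}+Ck^{-p/2}$ for all large $k$. Iteration
gives $\gamma_k\le Ck^{-p/2}$.
\end{proof}

Call a function $F$ of a complex symmetric $n\times n$ matrix \emph{odd} if it is
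smooth in the real and imaginary parts of the entries, and there is $O\in O(n)$ with
$F(O^TYO)=-F(Y)$ for all $Y$.

Our odd functions will be built from
$\bm\omega_q=(e^{2\pi\ri j/q})_{j=1}^q$. The sum of the $l$th powers of its entries
is $0$ for $1\le l<q$, and is $q$ for $l=q$. For $q\ne2$ there is $O_q\in O(q)$ with
\begin{equation}\label{eq:Oq}
 O_q\bm\omega_q=e^{\ri\pi/q}\bm\omega_q .
\end{equation}
Indeed, take $O_1=-1$. For $q\ge3$, the real and imaginary parts of $\bm\omega_q$ are
orthogonal and of equal length, and we rotate the plane they span.

\begin{proposition}[Invariance to all orders]\label{prop:odd}
For every odd $F$ and every integer $D\ge2$,
$\varlimsup|\E F(X_{[n]})|\le C_{F,D}k^{-D}$.
\end{proposition}

\begin{proof}
Fix $D$. Call a quantity \emph{negligible} if the $\varlimsup$ of its modulus is
$O(k^{-D})$. We prove the following statement by downward induction on $p$.
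\begin{center}
$(\mathrm H_p)$\quad $\E F(X_{[n]})$ is negligible for every $n$ and every odd $F$ with
$F(Y)=O(\|Y\|^p)$ near $0$.
\end{center}
Lemma~\ref{lem:moments} gives $(\mathrm H_{2D})$. Odd functions vanish at zero, so
$(\mathrm H_1)$ is the proposition. Assume $(\mathrm H_{p+1})$, and let $k$ be large.

\proofstep{1. Expansion over partitions}
Fix $X^{(1)},\dots,X^{(p)}\in\{X,\overline X\}$. By exchangeability,
$\E\prod_sX^{(s)}_{i_{2s-1}i_{2s}}$ depends only on which indices coincide. M\"obius
inversion writes it as a sum of bounded coefficients $c(\cP)$, over the partitions
$\cP$ of $\{1,\dots,2p\}$ on whose blocks $s\mapsto i_s$ is constant. Hence, for
deterministic $\bmy_s\in\bC^k$,
\begin{equation}\label{eq:partition}
 \E\prod_{s=1}^p\bmy_{2s-1}^TX^{(s)}\bmy_{2s}
 =\sum_\cP c(\cP)\prod_{\mathsf b\in\cP}\ \sum_{i=1}^k\ \prod_{s\in\mathsf b}\bmy_s(i).
\end{equation}
A term in which $\cP$ is a pairing is unchanged when every $\bmy_s$ is replaced by
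$O\bmy_s$, with $O$ orthogonal.

Let $F$ be as in $(\mathrm H_p)$, and let $F_p$ be its Taylor term of degree $p$. Both
$F_p$ and $F-F_p$ are odd, and $(\mathrm H_{p+1})$ applies to the second. Expand
$2\E F_p(X_{[n]})=\E F_p(X_{[n]})-\E F_p(O^TX_{[n]}O)$ monomial by monomial,
using~\eqref{eq:partition}. All pairings cancel. It remains to show that $c(\cP)$ is
negligible when $\cP$ has a block $\mathsf b_0$ of size $q\ne2$.

\proofstep{2. Isolating one coefficient}
Assign to the blocks $\mathsf b\in\cP$ disjoint sets of $|\mathsf b|$ coordinates in
$\{1,\dots,2p\}$, with $\{1,\dots,q\}$ assigned to $\mathsf b_0$. For
$s\in\mathsf b$, let $\bmy_s$ be $\bm\omega_{|\mathsf b|}$ placed on the coordinates
of $\mathsf b$. Let $F_\cP(X_{[2p]})$ be the product on the left
of~\eqref{eq:partition}. Disjoint supports remove every partition that does not
refine $\cP$. The vanishing power sums remove every proper refinement. Thus
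\[
 \E F_\cP(X_{[2p]})=c(\cP)\prod_{\mathsf b\in\cP}|\mathsf b|.
\]
By~\eqref{eq:Oq}, $F_\cP$ is odd with respect to $O_q\oplus I$.

\proofstep{3. The recursion}
Delete the vertices of the leads $1,\dots,q$, and take $\Lambda=\{q+1,\dots,2p\}$.
Lemma~\ref{lem:cavity} gives $X_{[2p]}=\phi(Y)$ for small $Y$. By (S2), $Y$ is
distributed as a corner of $X$ for $\cH_{N-q,\,k+q(d-2)}$. We may evaluate the
coefficients of $\phi$ at $z=E$, at a cost $o(1)$. Here
$\iota=I_q\otimes\mathbf 1_{d-1}$. So $\widehat O=(O_q\otimes I_{d-1})\oplus I$
commutes with $\Sigma$ and satisfies $\widehat OP=P(O_q\oplus I)$.

Let $\chi$ be a smooth function of the Hilbert--Schmidt norm, with small support
and equal to one near zero. Then
\[
 \chi(Y)F_\cP(\phi(Y))-F_\cP(P^TYP)
\]
is odd with respect to $\widehat O$, and it is $O(\|Y\|^{p+1})$. Its expectation is
negligible by $(\mathrm H_{p+1})$. So is $\E|1-\chi(Y)|$, by
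Lemma~\ref{lem:moments}.

We evaluate $\E F_\cP(P^TYP)$ by~\eqref{eq:partition}. The $q$ vectors of
$\mathsf b_0$ are now $-g\,\iota\bm\omega_q$ or $-\bar g\,\iota\bm\omega_q$, and the
power sums of $\iota\bm\omega_q$ are $d-1$ times those of $\bm\omega_q$. It follows
that $c(\cP)-\mu\,c'(\cP)$ is negligible, where
\[
 |\mu|=(d-1)|g(E)|^q=(d-1)^{1-q/2}\ne1 .
\]
The bounded sequence $c_k=\varlimsup|c(\cP)|$ thus satisfies
$c_k=|\mu|\,c_{k+q(d-2)}+O(k^{-D})$. If $q\ge3$, then $|\mu|<1$, and we iterate towards
larger $k$. If $q=1$, then $|\mu|>1$, and we iterate towards smaller $k$ until the
index is about $k/2$. In both cases $c_k=O(k^{-D})$.
\end{proof}

\subsection{The Gaussian limit}

\begin{proof}[Proof of Theorem~\ref{th:gauss}]
Take $z=E+\ri/N$; constants may now depend on $L$. Let $\sum^*_j$ run over
$N|\lambda_j-E|\le L$. Then $N\sum^*_j\bmu_j(o)^2\le(L^2+1)\Im G_{oo}$. Write
$\zeta=\sqrt N(\bmu(v)+\bmu'(v'))$, and let all suprema run over the pairs
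$\bmu,\bmu'$ in the statement. Theorem~\ref{th:local}(i) bounds $\E|G_{oo}|^{3/2}$, so
\begin{equation}\label{eq:third}
 \E\dim\mathcal E_N+\E\sup\E_*|\zeta|^3\le C.
\end{equation}
Also, uniformly in $\bmu,\bmu'$,
\begin{equation}\label{eq:variance}
 \E_*\zeta^2=|\bmu|^2+|\bmu'|^2+\frac2d\,\bmu\cdot A\bmu'
 =|\bmu|^2+|\bmu'|^2+\frac{2E}d\,\bmu\cdot\bmu'+o(1).
\end{equation}

\proofstep{1. Cumulants as a sum of squares}
Open $k/2$ edges as in~\eqref{eq:open}, and call the result $\cH$.
By~\eqref{eq:ward}, the real symmetric matrix $Q=\Im G^\circ$ is positive definite.
To an oriented edge $(v,v')$ of $\cH$ attach the vector
\[
 \bm\Xi=(Q^{1/2}\bme_v,\,Q^{1/2}\bme_{v'})\in\R^{2N}.
\]
Let $\mathcal Z$ be the average of $e^{-|\bm\Xi|^2}$ over these edges. Let $\nu$ be
the law with density $e^{-|\bm\Xi|^2}/\mathcal Z$ relative to the uniform law.

Fix $q\ne2$. Sample $2q$ independent uniform oriented edges of $\cH$, let
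$\mathsf G=(\bm\Xi_i\cdot\bm\Xi_j)$ be their Gram matrix, and put
\[
 F_q=\bigl((\bm\omega_q,\bm0)^T\,\mathsf G\,(\bm0,\overline{\bm\omega}_q)\bigr)^q
 e^{-\Tr\mathsf G}.
\]
This variable is bounded, because $\mathsf G\ge0$. The entry $\mathsf G_{ij}$ is the
trace of the $(i,j)$ block of $\Im K^\circ$. By~\eqref{eq:close}, $F_q$ is therefore a
smooth function of $Y$ near zero. For $O\in O(2q)$ the matrix $O\otimes I_2$ commutes
with $J$, so conjugating $Y$ by it conjugates $\mathsf G$ by $O$. Taking
$O=O_q\oplus I_q$ changes the sign of $F_q$. We insert a cutoff $\chi$ and set $z=E$ in
the coefficients, as above. Proposition~\ref{prop:odd} then gives
$\varlimsup|\E F_q|\le Ck^{-2q-1}$.

On the other hand, $e^{-\Tr\mathsf G}=\prod_ie^{-|\bm\Xi_i|^2}$, and the two groups of
$q$ edges are independent given $\cH$. Hence
\[
 \E[F_q\mid\cH]=\mathcal Z^{2q}|\mathsf T_q|^2,\qquad
 \mathsf T_q:=\E_{\nu^{\otimes q}}
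 \Bigl(\sum_{i=1}^q\bm\omega_q(i)\,\bm\Xi_i\Bigr)^{\otimes q},
\]
where $|\mathsf T_q|$ is the Euclidean norm of the tensor. This is nonnegative, so
after conditioning on simplicity we still have
\begin{equation}\label{eq:tensor}
 \limsup_{N\to\infty}\E\bigl[\mathcal Z^{2q}k^{2q}|\mathsf T_q|^2\bigr]\le C_q/k .
\end{equation}
Let $\bm\theta\in\R^{2N}$. Under $\nu^{\otimes q}$, the cumulants of
$\sum_i\bm\omega_q(i)\,\bm\theta\cdot\bm\Xi_i$ of order less than $q$ vanish. Its
$q$th moment therefore equals its $q$th cumulant, which is $q$ times the $q$th
cumulant of $\bm\theta\cdot\bm\Xi$ under $\nu$. Thus
\begin{equation}\label{eq:cum}
 |\cum_q^\nu(\bm\theta\cdot\bm\Xi)|\le|\bm\theta|^q\,|\mathsf T_q| .
\end{equation}

\proofstep{2. Eigenvectors are linear functions of $\bm\Xi$}
Let $\bmu\in\mathcal E_N$ with $|\bmu|\le L$, so that $|(A-z)\bmu|\le C/N$. For
$\bmy\in\R^N$, equation~\eqref{eq:open} gives
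\[
 \bmy\cdot\bmu=(G^\circ\bmy)^T(A-z)\bmu-(V^TG^\circ\bmy)^T(g+J')V^T\bmu .
\]
By~\eqref{eq:ward}, it follows that
$\sqrt N|\bmy\cdot\bmu|\le C(1+\sqrt N|V^T\bmu|)\,|Q^{1/2}\bmy|$. Therefore
$\zeta=\bm\theta\cdot\bm\Xi$ with
\[
 \bm\theta=\sqrt N\,(Q^{-1/2}\bmu,\,Q^{-1/2}\bmu'),\qquad
 |\bm\theta|^2\le C\Bigl(1+N\sum\nolimits_j^*|V^T\bmu_j|^2\Bigr).
\]
By~\eqref{eq:average} and~\eqref{eq:third}, the last expression has expectation at
most $Ck$. Hence $\sup|\bm\theta|\le k$ with probability $1-O(1/k)$.

\proofstep{3. Conclusion}
We have $|\bm\Xi|^2=\Tr\Im K^\circ$ for a single sampled edge, and this tends to
$2\sigma$ in the limit~\eqref{eq:Kcirc}. Let $k=k_N\to\infty$ sufficiently slowly.
By~\eqref{eq:tensor}, \eqref{eq:cum} and Step 2, the following hold in probability:
$\mathcal Z\to e^{-2\sigma}$; the total variation distance from $\nu$ to the uniform
law on oriented edges of $\cG$ tends to zero; and $\sup|\cum_q^\nu(\zeta)|\to0$ for
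each $q\ne2$.

Suppose that the theorem fails. Along a subsequence we can then choose graphs,
opened edges and vectors $\bmu,\bmu'$ for which these three limits hold,
$\E_*|\zeta|^3$ is bounded, and the difference in the theorem stays away from zero.
The variance of $\zeta$ under $\nu$ is at most $C/\mathcal Z$, so we may assume that it
converges to some $s\ge0$. By the method of moments, $\zeta\Rightarrow N(0,s)$ under
$\nu$, and hence also under the uniform law. The third-moment bound gives
$\E_*\zeta^2\to s$. By~\eqref{eq:variance}, the difference tends to zero, a
contradiction.
\end{proof}

\begin{remark}
There is a shorter route for a reader willing to quote the corollary
in~\cite[Section~2]{BS}. That result covers a fixed number of unit eigenvectors,
orthogonal to the constants, whose eigenvalues differ by $o(1)$. It states that, with
probability tending to one and uniformly over such tuples, their joint local law after
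multiplication by $\sqrt N$ is weakly close to a centered Gaussian law.
Equations~\eqref{eq:third} and~\eqref{eq:variance} fix the covariance and give
Theorem~\ref{th:gauss}. Section~\ref{sec:rot} and Steps 1--3 serve only to avoid this
citation.
\end{remark}

\section{Point-process convergence and the circular ensemble}\label{sec:pp}

\subsection{Microscopic tightness and Gaussian marks}

Fix a bulk energy $E$. From now on $g$, $m$ and $K_0$ are evaluated at $E$, and
$\sigma$, $\mathsf C$ are as in~\eqref{eq:ImK0}. Theorem~\ref{th:local}(i) bounds
$\E\Im N^{-1}\Tr G$ at all heights between $1/N$ and $1$. Expected counts in bounded
microscopic intervals are therefore bounded, and the point measures in the main
theorem are tight. Pass to a subsequence along which they converge in law. We must
show that the limit is $\Theta_1$.

Choose a real $w_0$ at which the limit almost surely has no point, and such that no
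$E_N=E+w_0/(N\sigma)$ is an eigenvalue of any finite graph. Only countably many $w_0$
are excluded. Put
\[
 x_j=N\sigma(\lambda_j-E_N),\qquad \mu_N=\sum_j\delta_{x_j}.
\]
Then $\mu_N\Rightarrow\mu$, where $\mu(\{0\})=0$ almost surely. In particular,
$\max_j|x_j|^{-1}$ is tight. As $\Theta_1$ is translation invariant, it suffices to
show that $\mu$ has the law of $\Theta_1$. For fixed $L\ge\sigma$ and large $N$, the
bound at height $L/(N\sigma)$ reads $\E\sum_jL/(x_j^2+L^2)\le C$. Hence
\begin{equation}\label{eq:counts}
 \E\mu_N([-L,L])\le CL,\qquad \E\sum_{|x_j|>L}x_j^{-2}\le C/L .
\end{equation}

Sample $n$ edges as in~\eqref{eq:W}, and write $\E_*$ for the average over them.
Define the \emph{marks} $\boxi_j=\sqrt N\,\mathsf C^{-1/2}W^T\bmu_j\in\R^{2n}$. They
satisfy $\E_*|\boxi_j|^2\le Cn$ for every $j$. Theorem~\ref{th:gauss} gives the joint
characteristic function of the eigenvector values on one edge, and the edges are
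independent. So, given the graph, the marks with $|x_j|\le L$ are asymptotically
independent standard Gaussian vectors: the L\'evy--Prokhorov distance between the
two laws tends to zero in probability. Set
\begin{align*}
 S_N(w)&=\sigma^{-1}\mathsf C^{-1/2}
 \Bigl(W^TG\bigl(E_N+\tfrac w{N\sigma}\bigr)W-\Re K_0\Bigr)\mathsf C^{-1/2}\\
 &=\sum_j\frac{\boxi_j\boxi_j^T}{x_j-w}-\sigma^{-1}\mathsf C^{-1}\Re K_0,
\end{align*}
and let $S_N=S_N(0)$, a real symmetric matrix of size $2n$.

\begin{lemma}[Orthogonal invariance]\label{lem:orth}
The matrices $S_N$ are tight. Every limit in law $S$ satisfies
$OSO^T\stackrel{\mathrm d}=S$ for all $O\in O(2n)$.
\end{lemma}

\begin{proof}
We have
\[
 S_N=\Re S_N(\ri R)+\sum_j\frac{R^2}{x_j(x_j^2+R^2)}\,\boxi_j\boxi_j^T .
\]
Theorem~\ref{th:local}(ii) applies to every slowly growing sequence $R=R_N$. Hence
$\Re S_N(\ri R)\to0$ in probability as $N\to\infty$ and then $R\to\infty$.
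By~\eqref{eq:counts}, the terms with $|x_j|>L$ have total expected norm at most
$CnR^2/L^2$. So, for large $R$ and then large $L$, $S_N$ is close in probability to
the sum over $|x_j|\le L$. In that sum the number of terms and the coefficients are
tight, and they depend only on the graph. The sum is therefore tight, and its marks
may be replaced asymptotically by independent standard Gaussian vectors. After this
replacement its law is orthogonally invariant.
\end{proof}

\subsection{Switching as a unitary symmetry}

The Cayley transform $\mathcal C(S)=(S-\ri)(S+\ri)^{-1}$ of a real symmetric matrix
is symmetric and unitary. Say that a random symmetric unitary matrix $U$ is
\emph{invariant} under a unitary $T$ if $TUT^T\stackrel{\mathrm d}=U$.

\begin{lemma}[Special unitary invariance]\label{lem:switch}
Let $n\ge2$, and let $S$ be a limit in law of $S_N$. Then $\mathcal C(S)$ is invariant
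under $SU(2n)$.
\end{lemma}

\begin{proof}
\proofstep{1. The Cayley transform depends on the cut graph}
Let $K=W^TG(E_N)W$ and $A^-=A-WJW^T$. Then
\[
 A^--E_N-\bar g^{-1}WW^T=A-E_N-W\overline K_0^{\,-1}W^T .
\]
The matrix $K-\overline K_0$ is invertible, since its imaginary part is positive
definite. Woodbury's identity and
$\overline K_0^{\,-1}-K_0^{-1}=\bar g^{-1}-g^{-1}$ give
\begin{align*}
 \mathcal U&:=I+(\bar g^{-1}-g^{-1})\,W^T(A^--E_N-\bar g^{-1}WW^T)^{-1}W\\
 &\phantom:=(I-K_0^{-1}K)(I-\overline K_0^{\,-1}K)^{-1}
 =K_0^{-1}(K-K_0)(K-\overline K_0)^{-1}\overline K_0 .
\end{align*}
By definition, $K-K_0=\sigma\mathsf C^{1/2}(S_N-\ri)\mathsf C^{1/2}$. Also
$\sigma\mathsf C=\Im K_0$ is a positive scalar multiple of $K_0\overline K_0$.
Therefore
\begin{equation}\label{eq:cayley}
 \mathcal U=\mathsf D\,\mathcal C(S_N)\,\mathsf D,\qquad
 \mathsf D=(K_0\overline K_0)^{1/2}K_0^{-1}.
\end{equation}
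The matrix $\mathsf D$ is a function of $J$, and it is symmetric and unitary. Moreover
\begin{equation}\label{eq:D}
 \mathsf D^{-2}=K_0\overline K_0^{\,-1}=I+(\bar g^{-1}-g^{-1})\,m\,(I-gJ),
\end{equation}
in which the coefficient of $J$ is nonzero.

\proofstep{2. The switching}
The pair $(A,W)$ is uniformly distributed. With probability $1-O(1/N)$, the $2n$
sampled endpoints are distinct and span only the sampled edges. Let $\Pi$ be the
permutation matrix exchanging coordinates $2$ and $3$. On this event the map
\[
 (A,W)\longmapsto(A^-+W\Pi J\Pi W^T,\ W\Pi)
\]
replaces the edges $v_1v_1'$, $v_2v_2'$ by $v_1v_2$, $v_1'v_2'$. It is a bijection of
the event onto itself, it preserves $A^-$ and $WW^T$, and it sends $\mathcal U$ to
$\Pi\,\mathcal U\Pi$. By~\eqref{eq:cayley}, the limit $\mathcal C(S)$ is invariant
under $T=\mathsf D^{-1}\Pi\mathsf D$.

\proofstep{3. The generated group}
The unitary matrices under which $\mathcal C(S)$ is invariant form a closed group. It
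contains $T$ and, by Lemma~\ref{lem:orth}, $O(2n)$. Its Lie algebra $\mathfrak g$
thus contains $Y$ and $TYT^{-1}$ for every real antisymmetric $Y$.

If all the $TYT^{-1}$ were antisymmetric, then $T^TT$ would commute with every such
$Y$, and would be scalar. But $T^TT=\mathsf D\Pi\mathsf D^{-2}\Pi\mathsf D$ is not
scalar: by~\eqref{eq:D}, the $(1,3)$ entry is nonzero in $\Pi\mathsf D^{-2}\Pi$ and
zero in $\mathsf D^{-2}$. So some traceless skew-Hermitian matrix $TYT^{-1}$ is not
real. Subtracting its real part, we find $\ri Z\in\mathfrak g$ with $Z\ne0$ real,
symmetric and traceless.

Now $\mathfrak g$ is stable under orthogonal conjugation. Diagonalize $Z$, exchange
two unequal diagonal entries, and subtract. This shows that $\mathfrak g$ contains
$\ri\diag(1,-1,0,\dots,0)$. Its orthogonal conjugates span $\ri$ times the real
symmetric traceless matrices. Hence $\mathfrak g\supseteq\mathfrak{su}(2n)$.
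\end{proof}

Invariance under $SU(n)$ leaves the law of the determinant free. Consistency in $n$
determines it.

\begin{lemma}[A characterization of the COE]\label{lem:coe}
For $n\ge1$ let $S^{(n)}$ be a random real symmetric $n\times n$ matrix, distributed
as the top left corner of $S^{(n+1)}$. Suppose that $U_n=\mathcal C(S^{(n)})$ is
invariant under $SU(n)$ for infinitely many $n$. Then $U_n$ has law
$\mathrm{COE}(n)$ for every $n$.
\end{lemma}

\begin{proof}
Realize $S^{(n-1)}$ as the corner of $S^{(n)}$, and write
$U_n=\begin{pmatrix}U'&\bmw\\\bmw^T&r\end{pmatrix}$. Since
$I-U_n=2\ri(S^{(n)}+\ri)^{-1}$, we have $r\ne1$, and the Schur complement formula and
Cramer's rule give
\begin{equation}\label{eq:corner}
 U_{n-1}=U'+\frac{\bmw\bmw^T}{1-r},\qquad
 \det U_{n-1}=-\frac{1-\bar r}{1-r}\,\det U_n .
\end{equation}
By the first identity, invariance of $U_n$ under $\diag(T,1)$ implies invariance of
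$U_{n-1}$ under $T$. So $U_n$ is invariant under $SU(n)$ for every $n$.

Every symmetric unitary matrix has the form $T_0T_0^T$ with $T_0$ unitary. Multiplying
$T_0$ on the right by a reflection changes the sign of $\det T_0$. Hence the orbits of
$SU(n)$ are the level sets of the determinant, and an invariant law is determined by
the law of the determinant. Under $\mathrm{COE}(n)$ the determinant is uniform on the
circle. It remains to show that $\E(\det U_n)^p=0$ for all integers $p\ge1$.

Let $n\ge2$, and let $\bm v$ be an independent uniform unit vector in $\bC^n$. By
invariance, $(\det U_n,r)$ has the law of $(\det U_n,\bm v^TU_n\bm v)$. Writing
$U_n=T_0T_0^T$, we see that $r$ is independent of $\det U_n$ and is distributed as
$\bm v^T\bm v$. This law is invariant under multiplication by a phase. Representing
$\bm v$ as a normalized complex Gaussian vector gives $\E|r|^2=2/(n+1)$ and
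$\E|r|^4=O(n^{-2})$. Expand the bounded function below to second order in $r,\bar r$.
Only the constant term and the term in $|r|^2$ have nonzero mean, so
\[
 \E\Bigl(\frac{1-\bar r}{1-r}\Bigr)^p=1-\frac{2p^2}{n+1}+O_p(n^{-3/2}).
\]
By~\eqref{eq:corner}, $|\E(\det U_n)^p|$ is at most the product of the moduli of these
factors over all larger indices. That product is zero.
\end{proof}

\subsection{Identification of the point-process limit}

Keep only the first endpoints $v_1,\dots,v_n$, which are independent uniform vertices.
With $\bm\zeta_j=(\sqrt N\bmu_j(v_i))_{i\le n}$, put
\[
 M_{N,n}=\sigma^{-1}\bigl(G_{v_iv_l}(E_N)-\delta_{il}\Re m\bigr)_{i,l\le n}
 =\sum_j\frac{\bm\zeta_j\bm\zeta_j^T}{x_j}-\sigma^{-1}\Re m .
\]

\begin{proposition}[The matrix Cauchy limit]\label{prop:cauchy}
For every $n$, we have $M_{N,n}\Rightarrow M_n$, where $\mathcal C(M_n)$ has law
$\mathrm{COE}(n)$.
\end{proposition}

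\begin{proof}
The matrix $S_N$ for $n$ edges is a corner of the one for $n+1$ edges. By
Lemma~\ref{lem:orth}, any subsequence has a further subsequence along which these
converge in law for every $n$. By Lemmas~\ref{lem:switch} and~\ref{lem:coe}, every
corner of each limit has a COE Cayley transform. Let $\mathsf P$ consist of the
odd-numbered columns of $\mathsf C^{1/2}$. Then $\mathsf P^T\mathsf P=I_n$ and
$M_{N,n}=\mathsf P^TS_N\mathsf P$. By orthogonal invariance, $\mathsf P^TS\mathsf P$
has the law of the $n\times n$ corner of $S$.
\end{proof}

\begin{proof}[Proof of the main theorem]
Let $\mathcal X$ be a bounded real multiset that can accumulate only at zero. For
$r\ge1$, let $\ell_r(\mathcal X)$ be its $r$th largest positive element and
$\ell_{-r}(\mathcal X)$ its $r$th smallest negative element. Use the value zero if
there is no such element. For a point measure $\mu$ without a point at zero, write
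$1/\mu$ for the multiset of reciprocals. The numbers $\ell_r(1/\mu)$ determine $\mu$,
and they are vaguely continuous at such $\mu$. We claim that, for each $r\ne0$,
\begin{equation}\label{eq:recover}
 \ell_r\bigl(\spec(M_{N,n}/n)\bigr)-\ell_r(1/\mu_N)\xrightarrow{\ \PP\ }0
 \qquad\text{as $N\to\infty$ and then $n\to\infty$}.
\end{equation}
Fix a large $L$, and write $M_{N,n}=M'+M''$ with
$M'=\sum_{|x_j|\le L}\bm\zeta_j\bm\zeta_j^T/x_j$.

\proofstep{1. Nearby eigenvalues}
Let $\mathsf G=(\bm\zeta_j\cdot\bm\zeta_l/n)$ be the Gram matrix of the vectors in
$M'$. Its size is tight. By Theorem~\ref{th:gauss} and the law of large numbers,
$\|\mathsf G-I\|\to0$ in probability in the iterated limit. The matrix $M'/n$ has the
same nonzero eigenvalues as $\mathsf G^{1/2}\diag(1/x_j)\mathsf G^{1/2}$. The entries
$1/x_j$ are tight, and the omitted reciprocals have modulus below $1/L$. Hence
\[
 \bigl|\ell_r(\spec(M'/n))-\ell_r(1/\mu_N)\bigr|\le1/L+o_\PP(1).
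\]

\proofstep{2. Distant eigenvalues}
For $i\ne l$, orthonormality gives $\E_*|M''_{il}|^2=\sum_{|x_j|>L}x_j^{-2}$.
By~\eqref{eq:counts}, the off-diagonal part of $M''/n$ has expected squared
Hilbert--Schmidt norm at most $C/L$. For the diagonal, the inequality
\[
 \Bigl|\frac{\mathbf 1_{|x|>L}}x-\frac1{x-\ri L}\Bigr|\le2\Im\frac1{x-\ri L}
\]
gives $|M''_{ii}|\le C+C|G_{v_iv_i}(E_N+\ri L/(N\sigma))|$. Apply
Theorem~\ref{th:local}(i) and a union bound over $i$. For every $\varepsilon>0$ we get
\[
 \limsup_{N\to\infty}\PP\bigl(\|M''/n\|>\varepsilon\bigr)
 \le C\varepsilon^{-2}(L^{-1}+n^{-1}).
\]
By Weyl's inequality, adding $M''/n$ changes $\ell_r$ by at most $\|M''/n\|$. Since
$L$ is arbitrary, \eqref{eq:recover} follows.

\proofstep{3. The sine process}
By Proposition~\ref{prop:cauchy}, the eigenvalues of $M_n/n$ are the reciprocals of
$-n\tan(\theta_j/2)$, where the $\theta_j$ are the eigenangles of $\mathrm{COE}(n)$.
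The law of the angles is symmetric under $\theta\mapsto-\theta$. So (E2) gives
$\sum_j\delta_{-n\tan(\theta_j/2)}\Rightarrow\Theta_1$. Consequently the first terms
in~\eqref{eq:recover} converge in law to $\ell_r(1/\Theta_1)$, jointly for any finite
set of indices $r$. The second terms converge jointly to $\ell_r(1/\mu)$. The two
families therefore have the same law, and $\mu$ is distributed as $\Theta_1$. This
identifies every subsequential limit and proves the theorem.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AW} M.~Aizenman and S.~Warzel, On the ubiquity of the Cauchy distribution in
spectral problems, \emph{Probab. Theory Related Fields} 163 (2015), 61--87.

\bibitem{AN} T.~Assiotis and J.~Najnudel, The boundary of the orbital beta process,
arXiv:1905.08684.

\bibitem{BS} \'A.~Backhausz and B.~Szegedy, On the almost eigenvectors of random
regular graphs, \emph{Ann. Probab.} 47 (2019), 1677--1725.

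\bibitem{BHKY} R.~Bauerschmidt, J.~Huang, A.~Knowles and H.-T.~Yau, Bulk eigenvalue
statistics for random regular graphs, \emph{Ann. Probab.} 45 (2017), 3626--3663.

\bibitem{BHY} R.~Bauerschmidt, J.~Huang and H.-T.~Yau, Local Kesten--McKay law for
random regular graphs, \emph{Comm. Math. Phys.} 369 (2019), 523--636.

\bibitem{BKY} R.~Bauerschmidt, A.~Knowles and H.-T.~Yau, Local semicircle law for
random regular graphs, \emph{Comm. Pure Appl. Math.} 70 (2017), 1898--1960.

\bibitem{Bollobas} B.~Bollob\'as, A probabilistic proof of an asymptotic formula for
the number of labelled regular graphs, \emph{European J. Combin.} 1 (1980), 311--316.

\bibitem{BO} A.~Borodin and G.~Olshanski, Infinite random matrices and ergodic
measures, \emph{Comm. Math. Phys.} 223 (2001), 87--123.

\bibitem{BEYY} P.~Bourgade, L.~Erd\H os, H.-T.~Yau and J.~Yin, Fixed energy
universality for generalized Wigner matrices, \emph{Comm. Pure Appl. Math.} 69 (2016),
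1815--1881.

\bibitem{BH} P.~Bourgade and J.~Huang, Loop equations characterize random matrix
statistics, arXiv:2607.07617.

\bibitem{Brouwer} P.~W.~Brouwer, Generalized circular ensemble of scattering matrices
for a chaotic cavity with nonideal leads, \emph{Phys. Rev. B} 51 (1995), 16878--16884.

\bibitem{CP} A.~Coja-Oghlan and W.~Perkins, Spin systems on Bethe lattices,
\emph{Comm. Math. Phys.} 372 (2019), 441--523.

\bibitem{Dyson} F.~J.~Dyson, Correlations between eigenvalues of a random matrix,
\emph{Comm. Math. Phys.} 19 (1970), 235--250.

\bibitem{Good} I.~J.~Good, A new formula for cumulants, \emph{Math. Proc. Cambridge
Philos. Soc.} 78 (1975), 333--337.

\bibitem{Gretton} A.~Gretton, K.~Borgwardt, M.~Rasch, B.~Sch\"olkopf and A.~Smola, A
kernel two-sample test, \emph{J. Mach. Learn. Res.} 13 (2012), 723--773.

\bibitem{HHW} Y.~He, J.~Huang and X.~Wang, Bulk universality of random regular graphs,
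arXiv:2610.08127.

\bibitem{HK} J.~Henheik and A.~Knowles, Bernoulli flow for Erd\H os--R\'enyi graphs,
arXiv:2609.15566.

\bibitem{HMY} J.~Huang, T.~McKenzie and H.-T.~Yau, Ramanujan property and edge
universality of random regular graphs, arXiv:2412.20263.

\bibitem{HY} J.~Huang and H.-T.~Yau, Spectrum of random $d$-regular graphs up to the
edge, \emph{Comm. Pure Appl. Math.} 77 (2024), 1635--1723.

\bibitem{JMRR} D.~Jakobson, S.~D.~Miller, I.~Rivin and Z.~Rudnick, Eigenvalue spacings
for regular graphs, in \emph{Emerging Applications of Number Theory}, Springer, 1999,
317--327.

\bibitem{Kesten} H.~Kesten, Symmetric random walks on groups, \emph{Trans. Amer. Math.
Soc.} 92 (1959), 336--354.

\bibitem{KG} V.~Koltchinskii and E.~Gin\'e, Random matrix approximation of spectra of
integral operators, \emph{Bernoulli} 6 (2000), 113--167.

\bibitem{LSY} B.~Landon, P.~Sosoe and H.-T.~Yau, Fixed energy universality of Dyson
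Brownian motion, \emph{Adv. Math.} 346 (2019), 1137--1332.

\bibitem{MW} C.~Mahaux and H.~A.~Weidenm\"uller, \emph{Shell-Model Approach to Nuclear
Reactions}, North-Holland, 1969.

\bibitem{McKay} B.~D.~McKay, The expected eigenvalue distribution of a large regular
graph, \emph{Linear Algebra Appl.} 40 (1981), 203--216.

\bibitem{Mehta} M.~L.~Mehta, \emph{Random Matrices}, 3rd ed., Elsevier, 2004.

\bibitem{OAI} OpenAI, GOE bulk universality for fixed-degree random regular graphs,
preprint dated 23 September 2026, \url{https://github.com/openai/math}.

\end{thebibliography}
\end{document}
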